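\documentclass[12pt]{amsart}
\usepackage{amssymb}

\begin{document}

\title[Weak type $(1,1)$ bounds for cubes]{A short proof that the weak type
$(1,1)$ constants for cubes tend to infinity with the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Aldaz proved that the best constant $c_d$ in the weak type $(1,1)$ inequality
for the centered maximal function over cubes in $\mathbb{R}^d$ tends to
infinity with $d$. We give a short elementary proof, which tests the
inequality on one explicit trigonometric polynomial and uses no probabilistic
limit theorem. It shows that $c_d$ is at least a constant times
$d^{1/2}(\log d)^{-3/2}$, improving the lower bound of order $d^{1/4}$ due to
Iakovlev and Str\"omberg.
\end{abstract}

\maketitle

\section{Introduction and result.}

For $x\in\mathbb{R}^d$ and $r>0$ write $Q(x,r):=x+[-r,r]^d$. The centered
Hardy-Littlewood maximal function over cubes is
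\[
M_d f(x):=\sup_{r>0}\frac{1}{|Q(x,r)|}\int_{Q(x,r)}|f(y)|\,dy,
\]
where $|\cdot|$ is Lebesgue measure. We are concerned with the smallest number
$c_d$ such that
\begin{equation}\label{weak}
\alpha\,|\{M_df\ge\alpha\}|\le c_d\|f\|_1
\qquad\text{for all }\alpha>0\text{ and }f\in L^1(\mathbb{R}^d).
\end{equation}

\medskip

\noindent{\bf Theorem.} {\em There is an absolute constant $\kappa>0$ such
that, for all sufficiently large $d$,
\[
c_d\ge \kappa\,\frac{\sqrt d}{(\log d)^{3/2}}.
\]
In particular, given $T>0$, we have $c_d\ge T$ in every dimension $d$ beyond
some $D(T)$.}

\medskip

The second assertion is the theorem of J. M. Aldaz \cite{Al}. It settled, for
cubes, the question of E. M. Stein and J.-O. Str\"omberg \cite{StSt} on whether
weak type bounds can be independent of the dimension. G. Aubrun \cite{Au}
simplified the proof, and also obtained
$c_d\ge \kappa_\varepsilon(\log d)^{1-\varepsilon}$ for $0<\varepsilon<1$.
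Later, A. S. Iakovlev and J.-O. Str\"omberg \cite{IS} showed that
$c_d\ge\kappa d^{1/4}$, which is the best earlier lower bound we know of. The
last two arguments are presented in the survey \cite{DGM}. In the other
direction, $c_d=O(d\log d)$ by \cite{StSt}, and J. Bourgain \cite{Bo} proved
that the $L^p$ bounds for $M_d$ are uniform in $d$ for each $p>1$.

The proofs in \cite{Al}, \cite{Au} and \cite{IS} all start from the counting
measure on $\mathbb{Z}^d$, an example used before by M. T. Men\'arguez and
F. Soria \cite{MS}. One has to estimate the maximal function at a point in
terms of the distribution of its coordinates modulo $1$, optimizing over the
radius, and then show that the favorable distributions occur often enough. The
simplest version known to us is Aubrun's qualitative one \cite[Section 1]{Au}.
Besides the optimization, it needs the multivariate Central Limit Theorem, the
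identification of the limit with a normalized Brownian motion, and Kolmogorov's
zero-one law.

We avoid all of these steps by giving each coordinate its own period. The test
function is a product of factors $1+\lambda\cos\lambda x_j$, with a different
frequency $\lambda$ for each $j$. Its averages over cubes are products of the
same kind, and for suitable radii their coefficient vectors are exactly
orthogonal. As a result the averages are concentrated on nearly disjoint sets,
and there is no need to find out where any of them is large.

The tools are classical. The test function is a Riesz product in independent
variables (cf. \cite[Chapter V, \S 7]{Zy}). Measuring the overlap of two
product densities by the integral of their geometric mean is the idea behind
S. Kakutani's theorem \cite{Ka}. The truncation of a periodic example in
Claim 4 is the one used in \cite{MS}, \cite{Al} and \cite{Au}, and the
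integration of the weak type inequality that follows it is the computation
familiar from N. Wiener's $L\log L$ estimate \cite{Wi}. No result from these
works is needed below.

\section{Proof.}

The plan is as follows. We exhibit $N$ averages of a periodic function, each
of mean $1$, and show that they barely overlap (Claims 1 and 2). Their maximum
then has mean close to $N$ (Claim 3). On the other hand, by (\ref{weak}) this
mean is at most about $c_d$ times a logarithm (Claim 4). We choose $N$ at the
end.

Fix integers $N\ge2$ and $d>2N$, and put $s:=d/N^2$ and $L:=2\pi d$.
Throughout, the indices $k$ and $l$ range over $\{N+1,\dots,2N\}$. Define
\[
f(x):=\prod_{j=1}^d\Big(1+\frac jd\cos\frac{jx_j}{d}\Big).
\]
This function is nonnegative and has period $L$ in each variable. Let
$\mathbb{P}$ be normalized Lebesgue measure on $[0,L]^d$, and let $\mathbb{E}$
denote the mean with respect to $\mathbb{P}$. The mean of a product of
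functions of different coordinates is the product of their means. Also,
$\cos(jx_j/d)$ has mean $0$, and its square has mean $1/2$. In particular,
$\mathbb{E}f=1$.

The average of $y\mapsto\lambda\cos\lambda y$ over $[t-r,t+r]$ is
$r^{-1}\sin(\lambda r)\cos(\lambda t)$. Hence the average of $f$ over
$Q(x,\pi k)$ equals
\[
F_k(x):=\prod_{j=1}^d\Big(1+a_{k,j}\cos\frac{jx_j}{d}\Big),
\qquad\text{where}\quad a_{k,j}:=\frac{\sin(\pi jk/d)}{\pi k}.
\]
Every factor lies in $[0,2]$, and $\mathbb{E}F_k=1$. Set $G:=\max_kF_k$ and
$a_k:=(a_{k,1},\dots,a_{k,d})$, and write $\|\cdot\|$ for the euclidean norm.

\medskip

{\em Claim 1: We have $\|a_k\|^2\le s$, and $\|a_k-a_l\|^2\ge s/40$ for
$k\ne l$.}

\medskip

{\em Proof.} Since $0<k,l<d$, the usual orthogonality relations for sines give
\[
\sum_{j=1}^d\sin\frac{\pi jk}{d}\sin\frac{\pi jl}{d}
=\frac14\sum_{j=1}^{2d}\Big(\cos\frac{\pi j(k-l)}{d}
-\cos\frac{\pi j(k+l)}{d}\Big)=\frac d2\,\delta_{kl}.
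\]
So the vectors $a_k$ are orthogonal, and $\|a_k\|^2=d/(2\pi^2k^2)$. As
$N<k\le 2N$ and $8\pi^2<80$, this number lies between $s/80$ and $s$.
\qed

\medskip

{\em Claim 2: We have $\mathbb{E}F_k^2\le e^{s}$, and
$\mathbb{E}\sqrt{F_kF_l}\le e^{-s/1280}$ for $k\ne l$.}

\medskip

{\em Proof.} First,
$\mathbb{E}F_k^2=\prod_j(1+a_{k,j}^2/2)\le e^{\|a_k\|^2}\le e^s$. Next, if
$p,q\in[0,2]$ then $(\sqrt p+\sqrt q)^2\le8$, so
\[
\sqrt{pq}=\frac{p+q}{2}-\frac{(\sqrt p-\sqrt q)^2}{2}
\le\frac{p+q}{2}-\frac{(p-q)^2}{16}.
\]
Let $p$ and $q$ be the $j$-th factors of $F_k$ and $F_l$. Taking means and
multiplying over $j$, we get from Claim 1 that
\[
\mathbb{E}\sqrt{F_kF_l}\le\prod_{j=1}^d\Big(1-\frac{(a_{k,j}-a_{l,j})^2}{32}\Big)
\le e^{-\|a_k-a_l\|^2/32}\le e^{-s/1280}.
\]
\qed

\medskip

{\em Claim 3: $\mathbb{E}G\ge N-N^2e^{-s/1280}$.}

\medskip

{\em Proof.} Given $x$, choose $l$ with $F_l(x)=G(x)$. Then
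$F_k(x)\le\sqrt{F_k(x)F_l(x)}$ for each $k\ne l$. Thus, at every point,
\[
\sum_kF_k\le G+\sum_{k<l}\sqrt{F_kF_l}.
\]
Now take means, using $\mathbb{E}F_k=1$ and Claim 2.
\qed

\medskip

{\em Claim 4: $\mathbb{E}G\le 2+c_d\,(s+\log N)$.}

\medskip

{\em Proof.} For a positive integer $R$, let $f_R$ be equal to $f$ on
$[-L,(R+1)L]^d$ and to $0$ elsewhere. All the radii $\pi k$ are smaller than
$L$, so $M_df_R\ge G$ on $[0,RL]^d$. By periodicity and (\ref{weak}), for every
$\alpha>0$,
\[
\alpha\,(RL)^d\,\mathbb{P}(G\ge\alpha)\le c_d\|f_R\|_1=c_d\,\big((R+2)L\big)^d.
\]
Letting $R\to\infty$ gives $\mathbb{P}(G\ge\alpha)\le c_d/\alpha$.

Put $\Lambda:=Ne^s>1$. By Claim 2,
$\mathbb{E}G^2\le\sum_k\mathbb{E}F_k^2\le\Lambda$, so we also have
$\mathbb{P}(G\ge\alpha)\le\Lambda/\alpha^2$. Therefore
\[
\mathbb{E}G=\int_0^\infty\mathbb{P}(G\ge\alpha)\,d\alpha
\le1+\int_1^\Lambda\frac{c_d}{\alpha}\,d\alpha
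+\int_\Lambda^\infty\frac{\Lambda}{\alpha^2}\,d\alpha
=2+c_d\log\Lambda.
\]
\qed

\medskip

{\em Completing the argument.} Let $N$ be the integer part of
$\sqrt{d/(1280\log d)}$, with $d$ so large that $N\ge6$. Then $2N<d$ and
\[
1280\log d\le s\le 5120\log d.
\]
The lower bound on $s$ gives $N^2e^{-s/1280}\le N^2/d\le1$, and the upper bound
gives $s+\log N\le5121\log d$. Comparing Claims 3 and 4, we conclude that
\[
c_d\ge\frac{N-3}{5121\log d}\ge\kappa\,\frac{\sqrt d}{(\log d)^{3/2}}
\]
for an absolute constant $\kappa>0$.
\qed

\end{document}
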